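\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[proposition]{Note}
\numberwithin{equation}{section}

\newcommand{\XX}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Ad}{Ad}

\title{Random Walks on Higher Rank Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be any lattice, co-compact or not, in a simple Lie group
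of real rank $r\geq 2$ with $q$ positive indivisible roots. It is
proved that simple random walk on $\Gamma$, with the lattice points of
a large ball as generators, obeys the local limit theorem
$p^{n}(x,y)\sim C_{x,y}R^{-n}n^{-r/2-q}$. The exponent is the one that
Bougerol found for the ambient Lie group. For $SL(3,\mathbb{Z})$ it
equals $4$. The result is stable under perturbation of the step
distribution. The proof is a renormalization of the edge of the
spectrum, in which the cusps are controlled by a Rellich identity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The local limit problem}
A probability measure $\mu$ on a countable group $\Gamma$ defines a
random walk with transition probabilities
$p^{n}(x,y)=\mu^{*n}(x^{-1}y)$. Suppose that $\mu$ is symmetric,
finitely supported and irreducible, and let $R$ be the radius of
convergence of the Green's function $\sum_{n}p^{n}(x,y)z^{n}$. Then
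$1/R$ is the norm of convolution by $\mu$ on $\ell^{2}(\Gamma)$. A
\emph{local limit theorem} identifies the subexponential factor by
which $p^{n}(x,y)$ differs from $R^{-n}$.

For walks with a compactly supported density on a semisimple Lie group
$G$, the problem was solved by Bougerol \cite{bougerol}. The factor is
a constant times $n^{-a}$, where
\begin{equation}\label{eq:a}
 a=r/2+q,
\end{equation}
$r$ is the real rank of $G$, and $q$ is the number of positive
indivisible restricted roots. Gou\"ezel and Lalley \cite{GL} showed
that the co-compact lattices of $PSL(2,\mathbb{R})$ inherit the
exponent $a=3/2$ of their ambient group. Gou\"ezel \cite{gouezel}
extended their theorem to all non-elementary hyperbolic groups, and so
to all co-compact lattices of rank one. He also raised the question
whether Bougerol's exponent passes to co-compact lattices in general.

The arguments of \cite{GL,gouezel} rest on Ancona's inequalities, and
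so on negative curvature. The same is true of their extensions to
relatively hyperbolic groups \cite{dussaule,DPT}. In higher rank there
are local limit theorems for isotropic walks on affine buildings
\cite{CW,parkinson}, which are diagonalized by the spherical transform,
and for certain finitely supported walks on dense subgroups of $G$
\cite{kogler}. We know of no published local limit theorem for a
finitely supported irreducible walk on a lattice in a real simple group
of higher rank. For non-uniform lattices such as $SL(3,\mathbb{Z})$ even
the polynomial lower bound derived in \cite{GL} from property RD is
unavailable, because that property fails \cite{chatterji}.

Throughout the paper $G$ is a connected simple Lie group with finite
center and real rank $r\geq2$, and $\Gamma$ is a lattice in $G$. We
write $\XX=G/K$ for the symmetric space, $o$ for its base point, and
$|g|=d(o,go)$.

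\begin{theorem}\label{thm:main}
For all sufficiently large $T$, simple random walk on $\Gamma$ with
generating set $\{\gamma\in\Gamma:|\gamma|\leq T\}$ satisfies
\begin{equation}\label{eq:llt}
 p^{n}(x,y)\sim C_{x,y}R^{-n}n^{-a}\qquad\text{for all }x,y\in\Gamma,
\end{equation}
where $C_{x,y}>0$ and $a$ is given by \eqref{eq:a}.
\end{theorem}

For $SL(m,\mathbb{Z})$ with $m\geq3$ the exponent is $(m^{2}-1)/2$.

\subsection{The edge of the spectrum}
The choice of step distribution is not delicate. Normalize Haar measure
so that $\Gamma\backslash G$ has volume one. Let $\Xi$ be the
Harish-Chandra function, and put
\[
 \phi=\phi_{T}=\one_{\{|g|\leq T\}}\Big/\int_{|g|\leq T}\Xi .
\]
For a function $k$ on $G$ or on $\Gamma$, let $k_{\Gamma}$ denote right
convolution by $k|_{\Gamma}$ on $\ell^{2}(\Gamma)$. Let
$\mathcal{C}(T,\delta)$ be the set of symmetric, irreducible, finitely
supported functions $\nu\geq0$ on $\Gamma$ such that
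\begin{equation}\label{eq:class}
 \|\nu_{\Gamma}-\phi_{\Gamma}\|<\delta
 \qquad\text{and}\qquad
 \sum_{|\gamma|>T}\nu(\gamma)e^{|\gamma|/T}<1 .
\end{equation}
Since $\Gamma$ is finitely generated, this set contains
$\phi|_{\Gamma}$ for large $T$. Thus Theorem~\ref{thm:main} is a
special case of the following.

\begin{theorem}\label{thm:edge}
There exist $\delta,c>0$ and $T_{0}<\infty$ with the following
property. Let $T\geq T_{0}$, and let $\mu$ be a probability measure
proportional to an element of $\mathcal{C}(T,\delta)$. Then there is
$C>0$ such that the spectral measure of $\mu_{\Gamma}$ at $\delta_{e}$
gives the interval $(R^{-1}-E,R^{-1}]$ mass
\[
 CE^{a}\bigl(1+O(E^{c})\bigr)\qquad\text{as }E\downarrow0 .
\]
Moreover \eqref{eq:llt} holds, with relative error $O(n^{-c})$ when
$x=y$.
\end{theorem}

\begin{note}
If $r$ is even then $a$ is a positive integer. The coefficients of an
algebraic function cannot then behave as in \eqref{eq:llt}
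\cite{flajolet}. So in even rank, and in particular for
$SL(3,\mathbb{Z})$, these Green's functions are transcendental. For
finitely supported walks on free groups they are algebraic
\cite{lalley}.
\end{note}

\begin{note}
The method is perturbative, and we make no claim about step
distributions far from $\phi_{T}$. On some groups the exponent is known
to depend on the step distribution \cite{cartwright}.
\end{note}

\subsection{Renormalization}
We regard the lattice as a periodic perturbation of $\XX$. Averaging
the walk against the heat kernel at time $t$ produces an effective
operator $M_{t}$ on $L^{2}(\XX)$. We show that $M_{t}$ approaches a
$G$-invariant operator as $t\to\infty$. In mean square, a periodic
fluctuation of mean zero and range $L$ affects the states at scale
$\sqrt{t}$ by a factor $(L^{2}/t)^{a/2}$. This has to be compared with
the diffusive factor $L^{2}/t$. In higher rank $a\geq4$, so the
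fluctuations die out. In rank one they do not.

A mean square estimate is not enough, because rare regions could carry
spectrum above the edge predicted by the average. We also need a bound
in operator norm. If $\Gamma$ is not co-compact, no two-sided bound of
this kind is true: the cusps are holes of every size. We prove a
one-sided bound. A low-energy state can be extrapolated linearly along
a Weyl chamber direction (Lemma~\ref{lem:rellich}). As a result, either
it sees an equidistributed environment, or it has mass in a hole and
pays for this in energy.

The effective operators are block spin transformations with a Gaussian
penalty, as in \cite{balaban}. The induction on scales is in the spirit
of the spectral renormalization of \cite{BFS} and of the treatment of
weak disorder in \cite{BK}. The equidistribution lemma is Margulis'
thickening argument \cite{KM}. Sections~\ref{sec:prelim}
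and~\ref{sec:averaging} contain the analytic tools,
sections~\ref{sec:effective} and~\ref{sec:step} the induction, and
sections~\ref{sec:edge} and~\ref{sec:asymptotics} the proof of
Theorem~\ref{thm:edge}.

\section{Preliminaries}\label{sec:prelim}

Hilbert spaces are real, and $B[v]$ stands for $\langle Bv,v\rangle$.
Constants $c,C$ depend only on $G$ and $\Gamma$ unless otherwise
stated. An irreducible root system of rank at least two has $q\geq3$,
so $a\geq4$.

\subsection{Radial operators}
Let $\fa$ be a Cartan subspace and $\rho$ the half-sum of the positive
roots, with multiplicities. An operator $k$ on $L^{2}(\XX)$ is
\emph{radial} if it commutes with $G$. It is then given by a Weyl group
invariant multiplier $\hat k(\lambda)$, $\lambda\in\fa^{*}$. If $k$ has
an integrable kernel, also written $k$, then
$\hat k(\lambda)=\int k\varphi_{\lambda}$, where the
$\varphi_{\lambda}$ are the spherical functions and $\varphi_{0}=\Xi$.
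All our radial operators are self-adjoint, so their multipliers are
real and even. Let $\Delta\geq0$ be the shifted Laplacian, with
multiplier $|\lambda|^{2}$. Put $\Pi_{t}=e^{-t\Delta/2}$.

We use the following standard facts \cite{GV,anker,AO}. Products over
$\alpha$ run over the positive indivisible roots. For $x\in\fa^{+}$ and
$L\geq1$,
\begin{equation}\label{eq:xi}
 \Xi(e^{x})\asymp e^{-\rho(x)}\prod_{\alpha}(1+\alpha(x)),\qquad
 \int_{|g|\leq L}\Xi^{2}\leq CL^{2a}.
\end{equation}
Since $|\varphi_{\lambda}|\leq\Xi$,
\begin{equation}\label{eq:herz}
 \|k\|\leq\int|k|\,\Xi,\qquad\text{and}\qquad
 |k(g)|\leq k(e)\Xi(g)\ \text{ if }\hat k\geq0 .
\end{equation}
The Plancherel measure of $\{|\lambda|^{2}\leq s\}$ is
\begin{equation}\label{eq:plancherel}
 c_{G}s^{a}\bigl(1+O(s^{1/2})\bigr)\qquad(s\leq1).
\end{equation}
For $t\geq1$ the kernel of $\Pi_{t}$ has uniformly bounded derivatives
of each order, and
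\begin{equation}\label{eq:heat}
 0\leq\Pi_{t}(g)\leq Ct^{-a}\,\Xi(g)\,e^{-c|g|^{2}/t}.
\end{equation}
Finally, if a radial kernel is supported in $\{|g|\leq L\}$, its
multiplier is entire of exponential type $L$. By Bernstein's inequality
its derivatives of order $i$ are at most $L^{i}\|k\|$. The Weyl group
acts irreducibly, so its quadratic Taylor term at $0$ is a multiple of
$|\lambda|^{2}$.

A \emph{bump} is a nonnegative, smooth, compactly supported function of
$|g|$. Fix a bump $\beta$ with $\hat\beta(0)=1$. Then
$|1-\hat\beta(\lambda)|\leq C|\lambda|^{2}$.

\subsection{Periodic operators}
An operator between the spaces $L^{2}(\XX)$ and $\ell^{2}(\Gamma)$, or
on one of them, is \emph{periodic} if it commutes with left translation
by $\Gamma$. The von Neumann trace of a periodic operator is
$\tau(B)=\int_{\Gamma\backslash G}B(go,go)\,dg$ on $L^{2}(\XX)$, and
$\tau(B)=B[\delta_{e}]$ on $\ell^{2}(\Gamma)$. Put
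$\|B\|_{2}^{2}=\tau(B^{*}B)=\tau(BB^{*})$. If $B_{1}\leq B\leq B_{2}$
and all three have finite $2$-norm, then
\begin{equation}\label{eq:sandwich}
 \|B\|_{2}\leq\|B_{1}\|_{2}+\|B_{2}\|_{2},
\end{equation}
because $\tau(B_{+}^{2})=\tau(B_{+}B)\leq\tau(B_{+}B_{2})$, and
similarly for $B_{-}$.

The \emph{mean} of a periodic operator on $L^{2}(\XX)$ is the radial
operator $\overline{B}=\int_{\Gamma\backslash G}g^{-1}Bg\,dg$. Taking
means preserves order and trace, and commutes with multiplication by
radial operators. Also $\overline{B}^{2}\leq\overline{B^{2}}$ for
self-adjoint $B$. For radial $Q$ it follows that
\begin{equation}\label{eq:BQ}
 \|BQ\|_{2}^{2}\leq\|\overline{B^{*}B}\|\,\|Q\|_{2}^{2}.
\end{equation}
We say that $B$ has \emph{range} $L$ if its kernel vanishes on pairs at
distance greater than $L$. If $B$ is self-adjoint of range $L\geq1$,
then \eqref{eq:xi} and both parts of \eqref{eq:herz} give
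\begin{equation}\label{eq:meansquare}
 \|\overline{B^{2}}\|\leq CL^{2a}\|B\|_{2}^{2}.
\end{equation}

For a radial kernel $k$ define $kJ:\ell^{2}(\Gamma)\to L^{2}(\XX)$ by
$kJu=\sum_{\gamma}u(\gamma)k(\cdot,\gamma o)$. Then
$(kJ)^{*}(k'J)=(kk')_{\Gamma}$, and the mean of $(kJ)(kJ)^{*}$ is
$k^{2}$. If $k$ is a bump then $kJ$ is bounded, because $\Gamma$ is
discrete. In general it follows that $\|kJ\|\leq C\int k^{\#}\Xi$,
where $k^{\#}$ is the supremum of $|k|$ over unit balls. Put
\[
 A_{t}=\Pi_{t}J .
\]
For $t\geq1$ we have $\|A_{t}\|\leq C$ and
$\|A_{t}\|_{2}=\|\Pi_{t}\|_{2}\leq Ct^{-a/2}$.

\subsection{The multiplier of a ball}

\begin{lemma}\label{lem:ball}
\emph{(a)} For every $\eta>0$ there is $m$ such that, for all large
$T$, $|\hat\phi(\lambda)|\leq\eta$ whenever $|\lambda|\geq m/T$.

\emph{(b)} For all large $T$ there is $t_{0}\asymp T^{2}$ such that
\[
 \hat\phi(\lambda)=1-t_{0}|\lambda|^{2}+O(t_{0}^{2}|\lambda|^{4}),\qquad
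 -1+c\leq\hat\phi(\lambda)\leq1-c\min(t_{0}|\lambda|^{2},1).
\]
\end{lemma}

\begin{proof}
The number $\hat\phi(\lambda)$ is the average of
$\varphi_{\lambda}/\Xi$ for the probability density $\phi\Xi$. By
\eqref{eq:xi}, under this density the Cartan projection $x$ satisfies
$x/T\to\rho/|\rho|$ in probability. So it suffices to consider $x$ with
$|x|\leq T$ and $\alpha(x)\geq cT$ for all $\alpha>0$. For such $x$,
the Harish-Chandra expansion, Gangolli's bounds on its coefficients and
the Gindikin--Karpelevich formula \cite[ch.~4]{GV} give
\[
 |\varphi_{\lambda}(e^{x})|\leq
 Ce^{-\rho(x)}\prod_{\alpha}\bigl(1+|\langle\lambda,\alpha\rangle|^{-1}\bigr)
\]
for regular complex $\lambda$ with $\operatorname{Im}\lambda=O(1/T)$.

Let $\lambda$ be real with $|\lambda|\geq m/T$, where $m$ is large.
Each function $z\mapsto\langle\lambda+z\rho,\alpha\rangle$ has one zero
$z_{\alpha}$, and one of these zeros has modulus at least $cm/T$.
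Choose a circle about $0$, of radius at most $(2q+3)/T$, at distance at
least $1/T$ from every $z_{\alpha}$. The maximum principle gives
\[
 |\varphi_{\lambda}(e^{x})|\leq Ce^{-\rho(x)}T^{q-1}(1+T/m)
 \leq C(T^{-1}+m^{-1})\Xi(e^{x}).
\]
This proves (a).

By the integral formula for $\varphi_{\lambda}$, the function
$\hat\phi$ is the characteristic function of a symmetric probability
measure on the ball of radius $T$ in $\fa$. Hence
\[
 1-\hat\phi(2\lambda)\leq2\bigl(1-\hat\phi(\lambda)^{2}\bigr)
 \leq4\bigl(1-\hat\phi(\lambda)\bigr).
\]
Double $\lambda$ until (a) applies with $\eta=1/2$. This gives
$1-\hat\phi(\lambda)^{2}\geq c\min(T^{2}|\lambda|^{2},1)$. Together with
Taylor's formula, it proves (b).
\end{proof}

\section{Averaging estimates}\label{sec:averaging}

Since $G$ is simple of higher rank, its action on $\Gamma\backslash G$
is exponentially mixing \cite{cowling,KS}. That is, there is an integer
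$j$ such that
\begin{equation}\label{eq:mixing}
 \Bigl|\int F(xg)F'(x)\,dx-\int F\int F'\Bigr|
 \leq Ce^{-c|g|}\|F\|_{C^{j}}\|F'\|_{C^{j}}
\end{equation}
for smooth functions $F,F'$ on $\Gamma\backslash G$. Call a periodic
operator $B$ on $L^{2}(\XX)$ \emph{$L$-local} if it has range $L\geq1$
and its kernel has $C^{j}$ norm at most $e^{L}$. For $|b|\leq L$ the
function $F_{b}(x)=B(xo,xbo)$ on $\Gamma\backslash G$ then has $C^{j}$
norm at most $Ce^{CL}$, and its integral is $\overline{B}(o,bo)$.

\subsection{Decorrelation}

\begin{lemma}\label{lem:decorrelation}
Let $V$ be self-adjoint and $L$-local, with $\overline{V}=0$. Let $k$
be a radial operator whose kernel satisfies $|k|\leq m\Xi$. Then
\[
 \|\overline{VkV}\|\leq Cm\bigl(L^{2a}\|\overline{V^{2}}\|+e^{-L}\bigr).
\]
\end{lemma}

\begin{proof}
Write $k=k_{1}+k_{2}$, where $k_{1}$ is the restriction of the kernel
to distances at most $C_{1}L$. By \eqref{eq:xi} and \eqref{eq:herz},
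$\|k_{1}\|\leq Cm(C_{1}L)^{2a}$. Since
$\pm Vk_{1}V\leq\|k_{1}\|V^{2}$, this accounts for the first term.

The kernel of $\overline{Vk_{2}V}$ at $(o,go)$ is
\[
 \iint_{|b|,|b'|\leq L}k_{2}(b^{-1}gb')
 \int_{\Gamma\backslash G}F_{b}(x)F_{b'}(xg)\,dx\;db\,db' .
\]
It vanishes for $|g|<(C_{1}-2)L$. By \eqref{eq:mixing} it is at most
$Cme^{CL-c|g|}\Xi(g)$, with $C$ independent of $C_{1}$. Choose $C_{1}$
large and apply \eqref{eq:herz}.
\end{proof}

\subsection{Equidistribution}
Identify $\XX$ with the Iwasawa group $S=N\exp\fa$, carrying left Haar
measure. For $s=ne^{x}\in S$ put $\rho(s)=\rho(x)$. Then
\[
 \cR(s)f(y)=e^{-\rho(s)}f(ys)
\]
is a unitary representation of $S$ on $L^{2}(\XX)$. Fix a unit vector
$X_{0}$ in the open Weyl chamber, and write
$\cR_{\ell}=\cR(e^{\ell X_{0}})$. Let $\cS_{1}$ and $\cS_{2}$ be the
left-invariant $L^{1}$ and $L^{2}$ Sobolev norms of order $j+\dim G$ on
$S$. The \emph{depth} of $x\in G$ is $\dep(x)=d(xo,\Gamma o)$. It is a
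function on $\Gamma\backslash\XX$.

\begin{lemma}\label{lem:equi}
There is $c_{0}>0$ with the following property. Let
$x\in\Gamma\backslash G$ and $\ell\geq0$. Let $\Phi$ be a smooth
function on $S$ supported in $\{z:\dep(xz)\leq c_{0}\ell\}$. Then
\[
 \Bigl|\int_{S}F(xze^{-\ell X_{0}})\Phi(z)\,dz-\int F\int\Phi\Bigr|
 \leq Ce^{-c\ell}\|F\|_{C^{j}}\cS_{1}(\Phi).
\]
\end{lemma}

\begin{proof}
By a partition of unity and the Sobolev inequality we may assume that
$\Phi$ is supported in a unit ball, and use its $C^{j}$ norm. Let $b$
be a smooth approximate identity at scale $\eta$ on the group
$Z_{K}(\fa)N^{-}$, which is transverse to $S$. Define a function on $G$
by $\widetilde\Phi(zu)=\Phi(z)b(u)$.

Conjugation by $e^{\ell X_{0}}$ does not expand $Z_{K}(\fa)N^{-}$. So
replacing our integral by
$\int_{G}F(xge^{-\ell X_{0}})\widetilde\Phi(g)\,dg$ costs
$C\eta\|F\|_{C^{1}}\|\Phi\|_{1}$. The map $g\mapsto xg$ has multiplicity
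at most $Ce^{Cc_{0}\ell}$ on the support of $\widetilde\Phi$. Hence the
push-forward of $\widetilde\Phi$ to $\Gamma\backslash G$ has $C^{j}$
norm at most $C\eta^{-C}e^{Cc_{0}\ell}\|\Phi\|_{C^{j}}$. Apply
\eqref{eq:mixing} with $\eta=e^{-c_{0}\ell}$ and $c_{0}$ small.
\end{proof}

Call a function \emph{$\ell$-regular of size $m$} if it has the form
$\cR_{\ell}\psi$, where $\cS_{2}(\psi)\leq m$ and $\psi$ is supported in
$\{\dep\leq c_{0}\ell\}$. Regular functions cannot distinguish a local
operator from its mean.

\begin{lemma}\label{lem:averaging}
There is $C_{0}$ with the following property. Let $B$ be self-adjoint
and $L$-local. Let $v$ be $\ell$-regular and $v'$ be $\ell'$-regular,
both of size $m$, with $\ell,\ell'\geq C_{0}L$. Then
$|\langle(B-\overline{B})v',v\rangle|\leq Cm^{2}e^{-L}$.
\end{lemma}

\begin{proof}
Write $v=\cR_{\ell}\psi$ and $v'=\cR_{\ell'}\psi'$, and assume by
symmetry that $\ell\leq\ell'$. The change of variable
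$y=ze^{-\ell X_{0}}$ gives
\[
 \langle Bv',v\rangle=\int_{|s|\leq L}e^{\rho(s)}
 \int_{S}F_{s}(ze^{-\ell X_{0}})\,\psi(z)\,
 \bigl(\cR(s')\psi'\bigr)(z)\,dz\,ds,
\]
where $s'=e^{-\ell X_{0}}se^{\ell'X_{0}}$. Because
$0\leq\ell\leq\ell'$, the norm of $\Ad(s')^{-1}$ on the Lie algebra of
$S$ is at most $Ce^{CL}$. So
$\cS_{1}(\psi\cdot\cR(s')\psi')\leq Cm^{2}e^{CL}$. Lemma~\ref{lem:equi}
allows us to replace $F_{s}$ by its integral, which turns $B$ into
$\overline{B}$. The total error is at most $Cm^{2}e^{CL-c\ell}$.
\end{proof}

\subsection{A Rellich identity}
The next lemma says that a state of low energy is close to a regular
function, unless it has mass in a cusp. The obvious energy estimate
would give the exponent $1/2$ in place of $3/4$, and this would not be
enough.

\begin{lemma}\label{lem:rellich}
Let $f$ be a smooth vector for $\cR$ with $\|f\|\leq1$ and
$\|\Delta f\|\leq1/t$. Let $\ell$ be larger than a suitable constant,
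with $\ell\leq\sqrt{t}$, and let $\chi$ be the indicator of
$\{\dep>c_{0}\ell/2\}$. Then there is a function $f_{\ell}$, the sum of
an $\ell$-regular and a $2\ell$-regular function of size $C$, such that
\[
 \|f-f_{\ell}\|\leq C(\ell^{2}/t)^{3/4}+3\|\chi f\| .
\]
\end{lemma}

\begin{proof}
We use the same letters for elements of the Lie algebra of $S$ and for
the corresponding skew-adjoint generators of $\cR$. In horospherical
coordinates,
\begin{equation}\label{eq:laplacian}
 \Delta=-\sum_{i=0}^{r-1}X_{i}^{2}-\sum_{h}Y_{h}^{2},
\end{equation}
where $(X_{i})$ is an orthonormal basis of $\fa$ and $(Y_{h})$ is a
basis of root vectors in the Lie algebra of $N$. We have
$[X_{0},Y_{h}]=\alpha_{h}(X_{0})Y_{h}$ with $\alpha_{h}(X_{0})>0$.
Evaluating $[X_{0},\Delta]$ on $f$ gives
\[
 \sum_{h}\alpha_{h}(X_{0})\|Y_{h}f\|^{2}=-\langle\Delta f,X_{0}f\rangle
 \leq\|\Delta f\|\,\Delta[f]^{1/2}\leq t^{-3/2}.
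\]
The operator $\beta$ equals $\cR(b)$ for some $b\in C_{c}^{\infty}(S)$,
and $Y\cR(s)=\cR(s)\Ad(s^{-1})Y$. So for each $Y=Y_{h}$ we can write
$Y\beta=\sum_{h'}\cR(b_{h'})Y_{h'}$ with $b_{h'}\in C_{c}^{\infty}(S)$.
Hence
\begin{equation}\label{eq:Y}
 \|Y\beta f\|+\|Y^{3}\beta f\|\leq Ct^{-3/4}.
\end{equation}

Next, $(1-\cR_{\ell})^{2}=X_{0}^{2}I$, where
$I=\int_{0}^{2\ell}\min(s,2\ell-s)\cR_{s}\,ds$. The $X_{i}$ commute with
each other and with $I$. So \eqref{eq:laplacian} gives
\[
 \|(1-\cR_{\ell})^{2}\beta f\|\leq
 \Bigl\|I\sum_{i}X_{i}^{2}\beta f\Bigr\|
 \leq\frac{C\ell^{2}}{t}+\sum_{h}\|IY_{h}^{2}\beta f\| .
\]
Fix $Y=Y_{h}$, and let $E_{n}$ be the spectral projection
$\one(e^{n}\leq|Y|<e^{n+1})$. Conjugation by $\cR_{s}$ multiplies $Y$
by $e^{s\alpha_{h}(X_{0})}$. Therefore $\cR_{s}E_{n}$ and
$\cR_{s'}E_{n}$ have orthogonal ranges once $|s-s'|\geq C$, and so
$\|IE_{n}\|\leq C\ell^{3/2}$. By \eqref{eq:Y},
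$\sum_{n\in\mathbb{Z}}\|E_{n}Y^{2}\beta f\|\leq Ct^{-3/4}$. We conclude
that
\[
 \|(1-\cR_{\ell})^{2}\beta f\|\leq C(\ell^{2}/t)^{3/4}.
\]

Let $\zeta:\Gamma\backslash\XX\to[0,1]$ be smooth with bounded
derivatives, equal to $1$ on $\{\dep\leq c_{0}\ell/2\}$ and supported in
$\{\dep\leq c_{0}\ell\}$. Put
$f_{\ell}=(2\cR_{\ell}-\cR_{2\ell})(\zeta\beta f)$. Then
\[
 f-f_{\ell}=(f-\beta f)+(1-\cR_{\ell})^{2}\beta f
 +(2\cR_{\ell}-\cR_{2\ell})\bigl((1-\zeta)\beta f\bigr).
\]
Since $\|f-\beta f\|\leq C/t$, the lemma follows.
\end{proof}

\section{Effective operators}\label{sec:effective}

\subsection{The induction hypothesis}
Let $\nu\in\mathcal{C}(T,\delta)$ and $\PP=\nu_{\Gamma}$. With $t_{0}$
as in Lemma~\ref{lem:ball}, put
\[
 H=t_{0}^{-1}\bigl(1-\PP/\|\PP\|\bigr),\qquad
 \omega=t_{0}^{-1}(1-\phi).
\]
Then $H\geq0$. Since $\nu\geq0$, the point $0$ lies in the spectrum of
$H$. For $t\geq t_{0}$ define
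\[
 W_{t}=tH+A_{t}^{*}A_{t},\qquad M_{t}=A_{t}W_{t}^{-1}A_{t}^{*},
\]
the latter whenever $W_{t}$ is invertible. Equivalently,
\begin{equation}\label{eq:variational}
 (1-M_{t})[v]=\min_{u\in\ell^{2}(\Gamma)}
 \bigl\{tH[u]+\|v-A_{t}u\|^{2}\bigr\}.
\end{equation}
Thus $0\leq M_{t}\leq1$ and $(1-M_{t})[A_{t}u]\leq tH[u]$. Applying this
to unit vectors $u$ with $H[u]\to0$ shows that
\begin{equation}\label{eq:critical}
 \|M_{t}\|=1 .
\end{equation}
The radial model is obtained by replacing $H$ with $\kappa\omega$ and
$A_{t}$ with $\Pi_{t}$:
\[
 M_{t}^{\kappa}=\frac{\Pi_{t}^{2}}{t\kappa\omega+\Pi_{t}^{2}},
 \qquad\tfrac12\leq\kappa\leq2 .
\]
By Lemma~\ref{lem:ball}, its multiplier satisfies
\begin{equation}\label{eq:model}
 1-\widehat{M_{t}^{\kappa}}\geq c\min(t|\lambda|^{2},1),\qquad
 1-\widehat{M_{t}^{\kappa}}=\kappa t|\lambda|^{2}+O(t^{2}|\lambda|^{4}).
\end{equation}

Fix a small $\eps_{0}>0$, and assume that $t_{0}\geq1/\eps_{0}$. Define
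\[
 \eps_{k+1}=\eps_{k}^{41/40},\qquad t_{k+1}=\eps_{k}^{-1/3}t_{k}.
\]
Then $t_{k}\geq1/\eps_{k}$ and $t_{k}/t_{0}\leq\eps_{k}^{-40/3}$. Let
$c_{1}>0$ be a small constant. Consider the following statement.

\medskip
\noindent$(\mathrm{I}_{k})$\quad
\emph{We have $W_{t_{k}}\geq c_{1}^{k+1}$. There is $\kappa_{k}$ with
$|\kappa_{k}-1|\leq\sum_{i<k}\eps_{i}^{1/2}$ such that
$D_{k}=M_{t_{k}}-M_{t_{k}}^{\kappa_{k}}$ satisfies}
\[
 D_{k}\leq\eps_{k},\qquad\|D_{k}\|_{2}\leq\eps_{k}t_{k}^{-a/2}.
\]

The operator inequality is one-sided. Deep in a cusp $M_{t}$ is almost
zero, so $\|D_{k}\|$ need not be small.

\begin{proposition}\label{prop:induction}
There are $c_{1},\eps_{0},\delta>0$ and $T_{0}$ such that
$(\mathrm{I}_{k})$ holds for all $k\geq0$, all $T\geq T_{0}$ and all
$\nu\in\mathcal{C}(T,\delta)$.
\end{proposition}

The case $k=0$ is treated in section~\ref{ssec:initial}, and the
inductive step in section~\ref{sec:step}. When $k$ is fixed we write
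$t,\eps,\kappa,A,W,M,D$ for the objects at scale $t_{k}$, and put
$\Lambda=\log(1/\eps)$. The symbol $\tO(x)$ denotes a quantity of size
at most $C\Lambda^{C}x$. These constants do not depend on $k$, $T$,
$\nu$ or $\eps_{0}$, and $\eps_{0}$ is taken small in terms of them.
Note that $c_{1}^{-k-1}=\tO(1)$.

\subsection{Locality}

\begin{lemma}\label{lem:local}
Assume $(\mathrm{I}_{k})$, and put $Z=AW^{-2}A^{*}$. There is $L$ with
$\sqrt{t}\leq L=\tO(\sqrt{t})$ such that the following hold.
\begin{enumerate}
\item There are self-adjoint $L$-local operators $D^{\flat},Z^{\flat}$
with
\[
 \|D-D^{\flat}\|+t^{a/2}\|D-D^{\flat}\|_{2}+\|Z-Z^{\flat}\|\leq\eps^{50}.
\]
\item If $\chi$ is the indicator of $\{\dep>L\}$, then
$\|\chi M\|\leq\eps^{50}$.
\item $\|\overline{(D^{\flat})^{2}}\|=\tO(\eps^{2})$, and hence
$\|\overline{D^{\flat}}\|=\tO(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an operator \emph{quasi-local} if it has norm $\tO(1)$ and lies
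within $O(e^{-c\Lambda^{2}})$ of a periodic operator of range
$\tO(\sqrt{t})$. Sums and products of quasi-local operators are
quasi-local. So is the inverse of a self-adjoint quasi-local operator
that is bounded below by $\Lambda^{-C}$, since $\tO(1)$ terms of the
Neumann series suffice.

Let $A^{\flat}$ be obtained from $A$ by cutting off the heat kernel
smoothly at distance $\Lambda\sqrt{t}$. By \eqref{eq:heat},
$\|A-A^{\flat}\|+t^{a/2}\|A-A^{\flat}\|_{2}=O(e^{-c\Lambda^{2}})$. So
$A$ is quasi-local.

The operator $Y=(1+tH)^{-1/2}$ is also quasi-local. To see this, first
restrict $\nu$ to $\{|\gamma|\leq\Lambda^{2}T\}$. By \eqref{eq:class}
this changes $\PP$ by at most $e^{-\Lambda^{2}}$, and it does not
increase the norm. Next, the function
$x\mapsto(1+(t/t_{0})(1-x))^{-1/2}$ is bounded and analytic in the
Bernstein ellipse of $[-1,1]$ with parameter $1+c\sqrt{t_{0}/t}$.
Approximate it by its Chebyshev expansion of degree
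$\lceil\Lambda^{2}\sqrt{t/t_{0}}\rceil$. Both errors are
$O(e^{-c\Lambda^{2}})$, because $t/t_{0}\leq e^{14\Lambda}$. The
resulting range is $\tO(\sqrt{t})$.

Since $W\geq c_{1}^{k+1}$ and $W\geq tH$, the quasi-local operator
$YWY=1-Y^{2}+YA^{*}AY$ is bounded below by $c_{1}^{k+1}/2$. Hence
$W^{-1}=Y(YWY)^{-1}Y$ is quasi-local.

In $M=AW^{-1}A^{*}$ and in $Z$, replace $A$ by $A^{\flat}$ and the
middle factor by a self-adjoint approximation of range $\tO(\sqrt{t})$.
The same construction applies to $M_{t}^{\kappa}$, with $\phi$ and
$\Pi_{t}$ in place of $\PP/\|\PP\|$ and $A$. The new kernels have
$C^{j}$ norm $e^{\tO(\sqrt{t})}$, because the heat kernel has bounded
derivatives. This gives (1) for a suitable $L\geq2\Lambda\sqrt{t}$. Part
(2) holds because $\chi A^{\flat}=0$. Part (3) follows from
\eqref{eq:meansquare}.
\end{proof}

\subsection{The initial scale}\label{ssec:initial}
In this subsection $s$ is a large parameter, $B=A_{s}$ and
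$\Sigma=BB^{*}$. We write $o(1)$ for a quantity that can be made
arbitrarily small by taking first $s$ large, and then $T$ large and
$\delta$ small.

\begin{lemma}\label{lem:initial}
\begin{enumerate}
\item $\|B\|\leq1+o(1)$.
\item $\|\PP-B^{*}\phi B\|=o(1)$.
\item $\|(\Sigma-1)Q\Pi_{t_{0}}\|_{2}=o(1)\|Q\|t_{0}^{-a/2}$, uniformly
over radial $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be a bump of integral one and small radius $\eta$. Then
$\hat b(0)\to1$ as $\eta\to0$.

(1) For fixed $b$ we have $\|\hat b(0)A_{s}-\Pi_{s}bJ\|=O(1/s)$, since
this difference is $\Pi_{s-1}(\hat b(0)-b)A_{1}$. So it suffices to show
that $\limsup_{s}\|\Pi_{s}bJ\|\leq1$. Let $\|v_{s}\|=1$ and
$f_{s}=\Pi_{s}v_{s}$. By Jensen's inequality,
\[
 \|(bJ)^{*}f_{s}\|^{2}\leq\int_{\XX}Ff_{s}^{2},\qquad
 F=\sum_{\gamma}b(\gamma o,\cdot).
\]
Here $F$ is a compactly supported function on $\Gamma\backslash G$ with
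integral one.

Push the measure $f_{s}(y)^{2}dy$ forward from $S$ to
$\Gamma\backslash G$, and let $m$ be a vague limit point as
$s\to\infty$. It has mass at most one. Since $\Delta[f_{s}]\to0$,
formula \eqref{eq:laplacian} shows that $\|\cR(z)f_{s}-f_{s}\|\to0$ for
every $z\in S$. Hence $m$ is invariant under right translation by $S$.
Take $\Phi\in C_{c}^{\infty}(S)$ of integral one. By
Lemma~\ref{lem:equi} and dominated convergence,
\[
 m(F)=\iint F(xze^{-\ell X_{0}})\Phi(z)\,dz\,dm(x)
 \longrightarrow m(\Gamma\backslash G)\leq1\qquad(\ell\to\infty).
\]

(2) By \eqref{eq:class} we may replace $\PP$ by $\phi_{\Gamma}$. Let
$\phi^{\pm}$ be the indicator of $\{|g|\leq T\pm2\eta\}$, with the same
normalizing constant as $\phi$. By \eqref{eq:xi} and \eqref{eq:herz},
$\|\phi^{\pm}-\phi\|\leq C\eta$. As kernels,
$b\phi^{-}b\leq\phi\leq b\phi^{+}b$, and therefore
\[
 \|\phi_{\Gamma}-(b\phi^{-}b)_{\Gamma}\|
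 \leq\|(b(\phi^{+}-\phi^{-})b)_{\Gamma}\| .
\]
Let $\cP=\one(\Delta\leq1/T)$. Keep $s$ and $b$ fixed and let
$T\to\infty$. Lemma~\ref{lem:ball}(a) gives
$\|\phi^{\pm}-\cP\phi^{\pm}\cP\|\to0$. Also
$\cP bJ=(\cP b\Pi_{s}^{-1})B$, so $\|\cP bJ-\hat b(0)\cP B\|\to0$. Hence
\[
 \|(b\phi^{\pm}b)_{\Gamma}-\hat b(0)^{2}B^{*}\phi^{\pm}B\|\to0 .
\]
Letting $\eta\to0$ proves (2).

(3) The operator $V=(\beta J)(\beta J)^{*}-\beta^{2}$ is $C$-local with
mean zero. As in (1),
\[
 \Sigma-1=\Pi_{s}V\Pi_{s}+(\Pi_{s}^{2}\beta^{2}-1)+O(1/s).
\]
Multiply on the right by $Q\Pi_{t_{0}}$. The second term contributes
$O(s/t_{0})\|Q\|t_{0}^{-a/2}$. For the first use \eqref{eq:BQ} and the
bound $\|\overline{V\Pi_{s}^{2}V}\|\leq Cs^{-a}$, which follows from
Lemma~\ref{lem:decorrelation} and \eqref{eq:heat}.
\end{proof}

We now verify $(\mathrm{I}_{0})$, with $\kappa_{0}=1$ and any prescribed
$\eps_{0}$. Fix $\eta>0$. By (3) and \eqref{eq:plancherel}, the range of
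$\one(t_{0}\Delta\leq\eta)$ contains a unit vector $v$ with
$\|\Sigma v-v\|=o(1)$. Testing (2) on $B^{*}v$ gives
$\|\PP\|\geq1-C\eta-o(1)$. Together with (1), (2) and
Lemma~\ref{lem:ball}, this yields
\begin{equation}\label{eq:aperiodic}
 \|\PP\|=1+o(1),\qquad\PP/\|\PP\|\geq-1+c .
\end{equation}

Put $\Pi=\Pi_{t_{0}}$ and $\psi=\phi-\Pi^{2}$, so that
$-2\leq\psi\leq1-c$. We have $A_{t_{0}}=\Pi_{t_{0}-s}B$, and so
$W_{t_{0}}=1-B^{*}\psi B+o(1)\geq c$. Therefore, up to an error that is
$o(1)$ in norm and $o(1)t_{0}^{-a/2}$ in $2$-norm,
\[
 M_{t_{0}}=\Pi\Theta\Pi,\qquad
 \Theta=B(1-B^{*}\psi B)^{-1}B^{*}=(1-\Sigma\psi)^{-1}\Sigma .
\]
On the other hand $M_{t_{0}}^{1}=\Pi(1-\psi)^{-1}\Pi$. By (1),
\[
 \Theta[v]=\max_{u}\bigl\{2\langle v,Bu\rangle-\|u\|^{2}+\psi[Bu]\bigr\}
 \leq(1-o(1)-\psi)^{-1}[v].
\]
This gives $D_{0}\leq o(1)$. Finally,
\[
 \Theta-(1-\psi)^{-1}=(1+\Theta\psi)(\Sigma-1)(1-\psi)^{-1},
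\]
so (3) gives $\|D_{0}\|_{2}=o(1)t_{0}^{-a/2}$.

\section{The renormalization step}\label{sec:step}

Assume $(\mathrm{I}_{k})$. Put
\[
 \theta=\eps^{-1/3},\qquad t'=\theta t,\qquad P=\Pi_{t'-t},\qquad
 \Omega=1-P^{2}/\theta,
\]
and write $M'=M_{t'}$. Note that $A_{t'}=PA$ and
$\frac12\leq\Omega\leq1$. In this section we identify radial operators
with their multipliers.

\subsection{The recursion}
Since $\theta D\leq\theta\eps$, the estimate \eqref{eq:model} gives
\begin{equation}\label{eq:coercive}
 \theta(1-M)+P^{2}\geq c .
\end{equation}
Hence $W_{t'}[u]\geq(\theta(1-M)+P^{2})[Au]\geq c\|Au\|^{2}$. Also
$W_{t'}\geq tH$. So $W_{t'}\geq c_{1}W$ if $c_{1}$ is small enough.
This is the first assertion of $(\mathrm{I}_{k+1})$.

Completing the square shows that, for any $v,f'\in L^{2}(\XX)$,
\[
 \|v-Pf'\|^{2}=\min_{F}\bigl\{\theta\|F-f'\|^{2}+\Omega^{-1}[v-PF]\bigr\}.
\]
Insert this in \eqref{eq:variational}, with $f'=Au$, and minimize over
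$u$ first. We get
\begin{equation}\label{eq:recursion}
 (1-M')[v]=\min_{F\in L^{2}(\XX)}
 \bigl\{\theta(1-M)[F]+\Omega^{-1}[v-PF]\bigr\}.
\end{equation}
The same formula takes $M_{t}^{\kappa'}$ to $M_{t'}^{\kappa'}$, for
every $\kappa'$.

Split $M$ into a radial part and a fluctuation:
\[
 M=M^{\circ}-V+O(\eps^{50}),\qquad
 M^{\circ}=M_{t}^{\kappa}+\overline{D^{\flat}},\qquad
 V=\overline{D^{\flat}}-D^{\flat}.
\]
By Lemma~\ref{lem:local}, after enlarging $L$ by a constant factor, the
operators $V$ and $V^{2}$ are $L$-local, and
\begin{equation}\label{eq:V}
 \overline{V}=0,\qquad\|V\|\leq C,\qquad V\geq-\tO(\eps),\qquad
 \|\overline{V^{2}}\|=\tO(\eps^{2}).
\end{equation}
Define the radial operators
\[
 \cW=\theta(1-M^{\circ})+\frac{P^{2}}{\Omega},\qquad
 Q=\frac{P}{\Omega\cW},\qquad
 \widetilde{M}=1-\frac1\Omega+\frac{P^{2}}{\Omega^{2}\cW}.
\]
Since $\theta\|\overline{D^{\flat}}\|$ is small, $\cW\geq c$. Thus
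$0\leq Q\leq CP$ and $|\widetilde{M}|\leq CP^{2}$. If we write $F=Qv+w$,
the expression minimized in \eqref{eq:recursion} becomes
\begin{equation}\label{eq:functional}
 (1-\widetilde{M})[v]+\cW[w]+\theta V[Qv+w]+O(\eps^{49})\|Qv+w\|^{2}.
\end{equation}
The choice $w=0$ gives
\begin{equation}\label{eq:lower}
 M'\geq\widetilde{M}-\theta QVQ-C\eps^{49}.
\end{equation}

\subsection{The one-sided estimate}

\begin{lemma}\label{lem:upper}
$M'\leq\widetilde{M}+\tO(\eps^{37/36})$.
\end{lemma}

\begin{proof}
Let $\|v\|=1$, let $F$ be the minimizer in \eqref{eq:recursion}, and
write $F=f+w$ with $f=Qv$. The minimum is at most $1$, so
\eqref{eq:coercive} gives $\|F\|\leq C$. Hence $\|w\|\leq C$. Also
$\|f\|\leq C$ and $\|\Delta f\|\leq C/t'$.

We first bound the mass of $f$ in the cusps. The Euler--Lagrange
equation is $\theta(1-M)F=P\Omega^{-1}(v-PF)$, so
$\|(1-M)F\|\leq C/\theta$. Let $\chi$ be the indicator of
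$\{\dep>L\}$. By Lemma~\ref{lem:local}(2), $\|\chi F\|\leq C/\theta$.
Therefore
\begin{equation}\label{eq:cusp}
 \|\chi f\|\leq\|w\|+C/\theta .
\end{equation}

Next we approximate $f$ by regular functions at two scales. Put
$s=\theta^{5/9}t$, and let $k_{s}$ be the kernel of $\Pi_{s}^{2}$
restricted to distances at most $\Lambda\sqrt{s}$. Then
$\|\Pi_{s}^{2}-k_{s}\|\leq\eps^{50}$, and $Vk_{s}V$ is $L_{1}$-local
with $L_{1}=C\Lambda\sqrt{s}\geq L$. Put $\ell_{0}=C_{2}L$ and
$\ell_{1}=C_{2}L_{1}$, where $C_{2}\geq\max(C_{0},2/c_{0})$ is a large
constant. Then
\[
 \ell_{0}^{2}/t'=\tO(\theta^{-1}),\qquad
 \ell_{1}^{2}/t'=\tO(\theta^{-4/9}).
\]
Let $f_{0}$ and $f_{1}$ be the approximations of $f$ that
Lemma~\ref{lem:rellich} provides for $\ell_{0}$ and $\ell_{1}$. By
\eqref{eq:cusp},
\begin{equation}\label{eq:approx}
 \|f-f_{0}\|\leq\tO(\theta^{-3/4})+C\|w\|,\qquad
 \|f-f_{1}\|\leq\tO(\theta^{-1/3})+C\|w\| .
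\end{equation}

Apply Lemma~\ref{lem:averaging} to $V$ and to $V^{2}$, and use
\eqref{eq:V}. Since $L\geq\eps^{-1/2}$, the following hold up to errors
$O(\eps^{10})$:
\begin{equation}\label{eq:four}
\begin{aligned}
 V[f_{0}]&=0, &\qquad \|Vf_{0}\|&\leq\tO(\eps),\\
 \langle Vf_{1},f_{0}\rangle&=0, &
 \|V(f_{0}-f_{1})\|&\leq\tO(\eps)\|f_{0}-f_{1}\| .
\end{aligned}
\end{equation}
Now apply Lemma~\ref{lem:averaging} to $Vk_{s}V$, and then
Lemma~\ref{lem:decorrelation}:
\[
 \|\Pi_{s}Vf_{1}\|^{2}\leq C\|\overline{Vk_{s}V}\|+O(\eps^{50})
 \leq\tO(\eps^{2})(t/s)^{4}.
\]
Here we used $a\geq4$. Since $f=\Pi_{s}f''$ with $\|f''\|\leq C$, it
follows that
\begin{equation}\label{eq:five}
 |\langle Vf_{1},f\rangle|\leq\tO(\eps)\theta^{-10/9}.
\end{equation}

We have the identity
\begin{multline*}
 V[f+w]=V[f-f_{0}+w]+V[f_{0}]+2\langle Vf_{0},w\rangle\\
 +2\langle V(f_{0}-f_{1}),f-f_{0}\rangle
 +2\langle Vf_{1},f\rangle-2\langle Vf_{1},f_{0}\rangle .
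\end{multline*}
For the first term use only the lower bound $V\geq-\tO(\eps)$. For the
others use \eqref{eq:four} and \eqref{eq:five}. Since
$\frac34+\frac13=\frac{13}{12}<\frac{10}{9}$ and $\|w\|\leq C$, the
estimates \eqref{eq:approx} give
\[
 V[f+w]\geq-\tO(\eps)\bigl(\theta^{-13/12}+\|w\|\bigr).
\]
Insert this in \eqref{eq:functional}. Because $\cW\geq c$,
\[
 (\widetilde{M}-M')[v]\geq
 c\|w\|^{2}-\tO(\eps\theta)\|w\|-\tO(\eps\theta^{-1/12})
 \geq-\tO\bigl(\eps^{2}\theta^{2}+\eps\theta^{-1/12}\bigr).
\]
With $\theta=\eps^{-1/3}$ this is the assertion.
\end{proof}

\subsection{The mean square estimate}
By \eqref{eq:herz}, the kernel of $Q^{2}$ is at most
$\|Q\|_{2}^{2}\,\Xi\leq Ct'^{-a}\Xi$ in absolute value. So
\eqref{eq:BQ} and Lemma~\ref{lem:decorrelation} give
\[
 \theta\|QVQ\|_{2}\leq\tO(\eps)\theta^{1-a/2}t'^{-a/2}
 \leq\tO(\eps/\theta)t'^{-a/2}.
\]
Let $\cP=\one(t'\Delta\leq\Lambda^{2})$, so that
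$\|\cP\|_{2}=\tO(t'^{-a/2})$. Compress \eqref{eq:lower} and the
inequality of Lemma~\ref{lem:upper} by $\cP$, and apply
\eqref{eq:sandwich}. This bounds $\|\cP(M'-\widetilde{M})\cP\|_{2}$.
Both $(1-\cP)M'$ and $(1-\cP)\widetilde{M}$ have $2$-norm at most
$\eps^{50}t'^{-a/2}$, because
$M'=\Pi_{t'/2}A_{t'/2}W_{t'}^{-1}A_{t'}^{*}$ and
$|\widetilde{M}|\leq CP^{2}$. Hence
\begin{equation}\label{eq:L2}
 \|M'-\widetilde{M}\|_{2}=\tO(\eps^{37/36})t'^{-a/2}.
\end{equation}

\subsection{The radial part}
It remains to compare $\widetilde{M}$ with the model. The operator
$\overline{D^{\flat}}$ has range $L$ and norm $\tO(\eps)$. By
Bernstein's inequality,
\[
 \overline{D^{\flat}}=-m-bt|\lambda|^{2}+\tO(\eps)t^{2}|\lambda|^{4},
 \qquad|m|+|b|=\tO(\eps).
\]
Put $\kappa'=\kappa+b$. Then
$M_{t}^{\kappa'}-M_{t}^{\kappa}=-bt|\lambda|^{2}+O(|b|t^{2}|\lambda|^{4})$,
and so
\[
 \theta(M^{\circ}-M_{t}^{\kappa'})
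 =-\theta m+\tO(\eps/\theta)t'^{2}|\lambda|^{4}.
\]
Let $\cW'$ be defined like $\cW$, with $M_{t}^{\kappa'}$ in place of
$M^{\circ}$, and put $\Upsilon=P^{2}/(\Omega^{2}\cW\cW')$. Then
$0\leq\Upsilon\leq CP^{2}$, and $\Upsilon\geq c$ where
$t'|\lambda|^{2}\leq1$. Moreover
\begin{equation}\label{eq:radial}
 \widetilde{M}-M_{t'}^{\kappa'}
 =\Upsilon\,\theta(M^{\circ}-M_{t}^{\kappa'})
 =-\theta m\Upsilon+\tO(\eps/\theta)P .
\end{equation}

The constant $m$ is controlled by the fact that $H$ is critical. Since
$M\leq1$, taking means gives $M^{\circ}\leq1+\eps^{50}$, so
$m\geq-\eps^{50}$. Suppose that $m>0$. Then \eqref{eq:model} and
\eqref{eq:radial} give $\widetilde{M}\leq1-c\theta m+\tO(\eps/\theta)$,
since $\theta m\leq1$. But $\|M'\|=1$ by \eqref{eq:critical}. So
Lemma~\ref{lem:upper} forces $\theta m\leq\tO(\eps^{37/36})$. In either
case
\[
 |\widetilde{M}-M_{t'}^{\kappa'}|\leq\tO(\eps^{37/36})P .
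\]
Combine this with Lemma~\ref{lem:upper} and \eqref{eq:L2}. Since
$37/36>41/40$, we obtain $(\mathrm{I}_{k+1})$ with
$\kappa_{k+1}=\kappa'$, provided that $\eps_{0}$ is small enough. This
proves Proposition~\ref{prop:induction}.\qed

\section{The spectral measure near the edge}\label{sec:edge}

From now on $T\geq T_{0}$ is fixed. Let
$\cN(E)=\tau(\one_{[0,E)}(H))$.

\begin{proposition}\label{prop:dos}
There is $C(\nu)>0$ such that $\cN(E)=C(\nu)E^{a}(1+O(E^{c}))$ as
$E\downarrow0$. The error is uniform over
$\nu\in\mathcal{C}(T,\delta)$.
\end{proposition}

\begin{proof}
For a self-adjoint periodic operator $B$, put
$n(B)=\tau(\one_{(1,\infty)}(B))$. We use the min--max principle for the
trace $\tau$ (see \cite{FK}). It shows that $n$ is monotone and
decreases under compression, and that
\begin{equation}\label{eq:minmax}
 n(B+B')\leq n(B+\eta)+\eta^{-2}\|B'\|_{2}^{2}\qquad(\eta>0).
\end{equation}

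Fix $k$, and let $E=x/t$ with $\eps^{2/3}\leq x\leq\eps^{1/4}$. Then
$W-x$ is positive and invertible, and $t(H-E)=(W-x)-A^{*}A$. The
Birman--Schwinger principle gives
\begin{equation}\label{eq:BS}
 \cN(E)=n\bigl(A(W-x)^{-1}A^{*}\bigr)=n\bigl(M+xZ+\tO(x^{2})\bigr),
\end{equation}
where $Z$ is as in Lemma~\ref{lem:local}. Let $z$ be the value at
$\lambda=0$ of the multiplier of $\overline{Z^{\flat}}$. Then
$z=\tO(1)$. Since $M^{2}\leq\|A\|^{2}Z$, we have
$\overline{Z}\geq c\overline{M}^{2}$, and hence $z\geq c$.

Put
\[
 \sigma=\frac{1}{4a+4},\qquad y=x^{1-4\sigma},\qquad
 \cP=\one(t\Delta\leq y).
\]
Then $\tau(\cP)\leq C(y/t)^{a}$, and the kernel of $\cP$ is at most
$\tau(\cP)\Xi$ in absolute value. On the range of $\cP$, Bernstein's
inequality gives $\overline{Z^{\flat}}=z+\tO(y)$. Apply \eqref{eq:BQ}
and Lemma~\ref{lem:decorrelation} to $Z^{\flat}-\overline{Z^{\flat}}$,
and apply \eqref{eq:BQ} and Lemma~\ref{lem:local}(3) to $D$. We get
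\[
 \|\cP(Z-z)\cP\|_{2}^{2}=\tO(y^{2})\tau(\cP),\qquad
 \|\cP D\cP\|_{2}^{2}=\tO(\eps^{2})\tau(\cP).
\]
Since $\eps\leq x^{3/2}$, both $x\cP(Z-z)\cP$ and $\cP D\cP$ have
squared $2$-norm $\tO(x^{3})\tau(\cP)$. Using \eqref{eq:minmax} with
$\eta=x^{1+\sigma}$, we may discard either of them at a cost of
\[
 \tO(x^{1-2\sigma})(y/t)^{a}=\tO(x^{2\sigma})E^{a}.
\]

To bound $\cN(E)$ from below, compress the operator in \eqref{eq:BS} by
$\cP$. To bound it from above, use $M\leq M_{t}^{\kappa}+\eps$ and
\[
 xZ\leq x\cP Z\cP+\tO(x^{1+2\sigma})\cP+\tO(x^{1-2\sigma})(1-\cP).
\]
The resulting majorant commutes with $\cP$. It is less than $1$ on the
range of $1-\cP$, because $M_{t}^{\kappa}\leq1-cy$ there. Thus, up to an
error $O(x^{\sigma})E^{a}$, the number $\cN(E)$ lies between the two
numbers
\[
 n\bigl(\cP(M_{t}^{\kappa}+xz\pm Cx^{1+\sigma})\cP\bigr).
\]
These are computed by \eqref{eq:model} and \eqref{eq:plancherel}. The
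result is
\[
 \cN(E)=C_{k}E^{a}\bigl(1+O(\eps_{k}^{\sigma/4})\bigr),\qquad
 C_{k}=c_{G}(z/\kappa_{k})^{a},
\]
for all $E$ in the interval
$I_{k}=[\eps_{k}^{2/3}/t_{k},\,\eps_{k}^{1/4}/t_{k}]$.

The right endpoint of $I_{k+1}$ is $\eps_{k}^{41/160+1/3}/t_{k}$, which
belongs to $I_{k}$. So the intervals $I_{k}$ cover a right neighborhood
of $0$, and $C_{k+1}/C_{k}=1+O(\eps_{k}^{\sigma/4})$. Hence $C_{k}$
converges to a limit $C(\nu)\in(0,\infty)$, with relative error
$O(\eps_{k}^{\sigma/4})$. Finally, $t_{0}E\geq\eps_{k}^{14}$ on $I_{k}$
gives $\eps_{k}\leq(t_{0}E)^{1/14}$ there. So the error is $O(E^{c})$.
None of the constants in the error terms depends on $\nu$.
\end{proof}

\section{Asymptotics of transition probabilities}\label{sec:asymptotics}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Let $\mu$ be proportional to $\nu\in\mathcal{C}(T,\delta)$. The
statement about the spectral measure is Proposition~\ref{prop:dos},
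after a change of scale. By the spectral theorem,
\[
 \nu^{*n}(e)=\tau(\PP^{n})=\|\PP\|^{n}\int(1-t_{0}E)^{n}\,d\cN(E).
\]
By \eqref{eq:aperiodic}, the negative spectrum of $\PP$ makes an
exponentially small contribution. Integrating by parts and using
Proposition~\ref{prop:dos}, we get
\begin{equation}\label{eq:diagonal}
 \nu^{*n}(e)=C'(\nu)\|\PP\|^{n}n^{-a}\bigl(1+O(n^{-c})\bigr),
 \qquad C'(\nu)>0,
\end{equation}
uniformly over $\mathcal{C}(T,\delta)$. This is \eqref{eq:llt} for
$x=y$.

The off-diagonal case follows from the uniformity. Fix
$\gamma\in\Gamma$, and put
$\nu_{s}=\nu+s(\delta_{\gamma}+\delta_{\gamma^{-1}})$ and
$\PP_{s}=(\nu_{s})_{\Gamma}$. The inequalities \eqref{eq:class} are
strict, so $\nu_{s}\in\mathcal{C}(T,\delta)$ for small $s\geq0$. By
\eqref{eq:diagonal}, $\log C'(\nu_{s})$ is a uniform limit of continuous
functions of $s$, so it is continuous. The function
$s\mapsto\|\PP_{s}\|/\|\PP\|$ is convex, so it has a right derivative
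$b$ at $0$. Consequently, for each $s\geq0$,
\[
 f_{n}(s):=\frac{\tau(\PP_{s/n}^{\,n})}{\tau(\PP^{n})}
 \longrightarrow e^{bs}\qquad(n\to\infty).
\]
The $f_{n}$ are polynomials with nonnegative coefficients, so they are
locally uniformly bounded on $\mathbb{C}$. By Vitali's theorem they
converge locally uniformly, and therefore
\[
 \frac{2\nu^{*(n-1)}(\gamma)}{\nu^{*n}(e)}=f_{n}'(0)\longrightarrow b .
\]
By irreducibility there is $i$ with $\nu^{*i}(\gamma)>0$. The inequality
$\nu^{*(n-1)}(\gamma)\geq\nu^{*i}(\gamma)\nu^{*(n-1-i)}(e)$ and
\eqref{eq:diagonal} then show that $b>0$. Taking $\gamma=x^{-1}y$ gives
\eqref{eq:llt}.
\end{proof}

\end{document}
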